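\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Waring's problem below the square-root barrier]{On Waring's problem and sums of mixed powers of primes over $\F_q[t]$ below the square-root barrier}
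\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $2\le k_1\le\dots\le k_n$ be integers with $1/k_1+\dots+1/k_{n-1}>1$. Let $p$ be a prime that is large in terms of these exponents, and let $q$ be a large power of $p$. We show that every polynomial of large degree in $\F_q[t]$ has the form $x_1^{k_1}+\dots+x_n^{k_n}$ with irreducible $x_i$ of the expected degrees. Away from a fixed hypersurface we prove the Hardy--Littlewood formula, with a power saving. In particular $k+2$ $k$-th powers of primes suffice, which is one more than is conjectured for unrestricted $k$-th powers. The previous bound for unrestricted powers was $2k+1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Given integers $2\le k_1\le\dots\le k_n$ and $f\in\F_q[t]$, Waring's problem asks for solutions of
\begin{equation}\label{eq:main}
F(\bm x):=x_1^{k_1}+\dots+x_n^{k_n}=f
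\end{equation}
in which no term is much larger than $f$. Put
\[
\theta=\frac1{k_1}+\dots+\frac1{k_n},\qquad L=\operatorname{lcm}(k_1,\dots,k_n),
\]
and let $D\ge\deg f$ be a multiple of $L$. If we require $\deg x_i\le D/k_i$, then about $q^{\theta D}$ tuples share about $q^D$ values. So $\theta\ge1$ is necessary for all $f$ to be represented, and for $\theta>1$ one expects about $q^{(\theta-1)D}$ solutions. On the other hand, even square-root cancellation in every exponential sum would only allow the circle method to reach $\theta>2$. This limit is known as the square-root barrier.

For equal exponents, let $G_q(k)$ be the least $n$ such that every $f$ of large degree is a sum of $n$ $k$-th powers of polynomials of degree at most $\lceil\deg f/k\rceil$. (We only consider characteristic $p>k$, where no $f$ has to be excluded.) The analogue of the classical conjecture is that $G_q(k)\le k+1$ for large $q$. After work of Kubota \cite{Kubota}, Liu--Wooley \cite{LW} proved a bound of order $k\log k$. Glas--Hochfilzer \cite{GH} answered Davenport's question on the sixth moment of cubic Weyl sums and deduced the asymptotic formula for seven cubes in every characteristic other than $3$. For large $p$ and $q$, Sawin \cite{Sawin} obtained the asymptotic formula with about $4k$ variables, and Hase-Liu \cite{HL} has recently reached $2k+1$. The results of \cite{GH} and \cite{HL} stop exactly at the barrier. Over the integers, the bound $G(k)\ll k$ is a recent theorem of Chow--Dietmann \cite{CD}.

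Our first result comes within one variable of the conjecture, and it does so with prime variables.

\begin{theorem}\label{th:waring}
For every $k\ge2$ there are constants $p_0$ and $C_0$ with the following property. If $p>p_0$ and $q\ge C_0^{\,p}$ is a power of $p$, then every $f\in\F_q[t]$ of sufficiently large degree is a sum of $k+2$ $k$-th powers of irreducible polynomials of degree $\lceil\deg f/k\rceil$. In particular, $G_q(k)\le k+2$.
\end{theorem}

The irreducible polynomials are not required to be monic. Browning--Glas--Wang \cite{BGW} have shown that three cubes do not suffice, so over these fields $G_q(3)$ is $4$ or $5$. For comparison, the integer analogue is known with eight cubes of primes \cite{Eight}.

Theorem \ref{th:waring} is a special case of a result for arbitrary exponents. Our only assumption on them is
\begin{equation}\label{eq:hyp}
\frac1{k_1}+\dots+\frac1{k_{n-1}}>1 .
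\end{equation}

\begin{theorem}\label{th:mixed}
Assume \eqref{eq:hyp}. There are constants $p_0$ and $C_0$, depending only on the exponents, with the following property. Let $p>p_0$ and let $q\ge C_0^{\,p}$ be a power of $p$. Then for every $f\in\F_q[t]$ of sufficiently large degree, \eqref{eq:main} has a solution in irreducible polynomials $x_i$ of degree $D/k_i$, where $D$ is the least multiple of $L$ with $D\ge\deg f$.
\end{theorem}

In other words, whenever a set of exponents satisfies the naive counting condition strictly, one further power of arbitrarily high exponent is enough. For example, $k$ $k$-th powers and two $K$-th powers suffice for every $K\ge k$. Here $\theta=1+2/K$, so the theorem covers values of $\theta$ arbitrarily close to $1$. It also shows that every large $f$ is of the form
\[
x_1^2+x_2^3+x_3^4+x_4^5
\]
with irreducible $x_i$. Over the integers this problem of ascending powers goes back to Roth \cite{Roth}, who used $50$ unrestricted variables; Liu--Zhao \cite{LZ} use $13$.

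We in fact prove an asymptotic formula. Below the barrier the number of all solutions need not have the expected size, because of linear subspaces; see \cite[Proposition 2]{HL}. As in Manin's conjecture, we therefore remove a proper closed subset. Call $\Delta\in\mathbb Z[x_1,\dots,x_n]$ \emph{weighted homogeneous} if it is homogeneous when $x_i$ has weight $1/k_i$. For such a $\Delta$, put
\[
R(f)=\#\{\bm x\in\F_q[t]^n:\ \deg x_i\le D/k_i,\ F(\bm x)=f,\ \Delta(\bm x)\ne0\}.
\]
Let $R^*(f)$ count those of these solutions in which each $x_i$ is irreducible of degree $D/k_i$. For a place $\pi$ of $\F_q(t)$ with valuation ring $\cO_\pi$, define
\[
\fS_\pi(f)=\lim_{\mu\to\infty}|\pi|^\mu\Prob\bigl(F(\bm x)\equiv f\bmod\pi^\mu\bigr),
\]
where $\bm x$ is uniformly distributed on $\cO_\pi^n$ and $f$ is replaced by $t^{-D}f$ at the infinite place. Put $\fS(f)=\prod_\pi\fS_\pi(f)$. Define $\fS^*(f)$ in the same way, with $\bm x$ uniformly distributed on $(\cO_\pi^\times)^n$.

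\begin{theorem}\label{th:asymp}
Assume \eqref{eq:hyp}. There are constants $p_0,C_0,c>0$ and a non-zero weighted homogeneous polynomial $\Delta$, depending only on the exponents, with the following property. Let $p>p_0$ and let $q\ge C_0^{\,p}$ be a power of $p$. Then, uniformly for $D\in L\mathbb N$ and $f\neq0$ with $\deg f\le D$,
\begin{align*}
R(f)&=\fS(f)\,q^{(\theta-1)D+n-1}+O\bigl(q^{(\theta-1-c/p)D}\bigr),\\
\frac{D^n}{k_1\cdots k_n}R^*(f)&=\fS^*(f)\,(q-1)^nq^{(\theta-1)D-1}+O\bigl(q^{(\theta-1-c/p)D}\bigr).
\end{align*}
Both $\fS(f)$ and $\fS^*(f)$ are $\gg(\log D)^{-C_0}$.
\end{theorem}

The strict inequality in \eqref{eq:hyp} cannot be relaxed in general. If $F$ is a sum of three squares and $-f$ is a square, then $\fS_\pi(f)=1+|\pi|^{-1}$ for almost all $\pi$, and the singular series diverges. Over the integers even solubility can fail in the case of equality, as Jagy--Kaplansky \cite{JK} found for $x^2+y^2+z^9$.

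The results have two limitations. First, the case of $k+1$ $k$-th powers gives equality in \eqref{eq:hyp} and remains open. Second, we need $q$ to be a large power of $p$, so prime fields are not covered, whereas \cite{GH}, \cite{Sawin} and \cite{HL} do allow them. We have not computed $p_0$.

\subsection*{Outline}
The solutions of \eqref{eq:main} are the $\F_q$-points of a variety defined by $O(D)$ equations of bounded degree in $O(D)$ variables. Its Betti numbers are at most $C^D$. For large $q$ it is therefore enough to control its cohomology in the top $\varepsilon D$ degrees.

We never estimate an individual minor arc sum. Instead we express the whole minor arc contribution through the auxiliary equation
\[
F(\bm x)-f=Gh,\qquad G=g^p,\quad\deg g\le\rho ,
\]
in the spirit of the divisor identity behind the delta method \cite{DFI}. We then let all roots of $f$ collapse to $t=0$. In the limit the solutions become polynomial curves through a fixed general point of an affine hypersurface. The corresponding contraction of spaces of based curves is familiar from \cite{FM}. The minor arcs are then governed by a singular locus, as in the Hooley--Katz theorem \cite{HK}. This locus essentially consists of the curves whose coordinates all vanish to order greater than $\rho$ at $t=0$.

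The variable $g$ costs $\rho$ cohomological degrees, while the singular locus saves $(1+\eta)\rho$, where
\[
\eta=2\Bigl(\frac1{k_1}+\dots+\frac1{k_{n-1}}-1\Bigr)>0 .
\]
It is essential that $G$ is a $p$-th power. The multiples of $g^p$ then form a linear subspace of the possible $G$, of codimension only $\deg g$. With unrestricted $G$ the same argument would lead back to $\theta>2$. Cosets of $p$-th powers play a different role in the work of Sawin--Shusterman \cite{SS}, which also requires $q$ to be a large power of $p$.

Section \ref{sec:back} collects the tools. In Section \ref{sec:curves} we show that the limiting curves deform freely, outside a set whose codimension is linear in $D$. Statements of this kind in characteristic zero are the subject of \cite{LRT}. Our proof is elementary and was suggested by Van de Ven's splitting argument \cite{VdV}. We pass to characteristic $p$ by a weighted degeneration; a different degeneration of Jacobian equations appears in \cite{HLB}. Section \ref{sec:aux} treats the auxiliary equation, with primes detected by sheaves as in \cite{SawinShort}. Section \ref{sec:circle} evaluates the major arcs, and Section \ref{sec:waring} completes the proofs.

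\subsection*{Conventions}
We assume \eqref{eq:hyp} throughout, so that $n\ge4$. We write $e_i=D/k_i$ and $F_i=k_ix_i^{k_i-1}$, and we always take $D$ large and $p>k_n$. The letters $c,c_0,c_1,\dots$ and $C$ denote positive constants depending only on the exponents, and $C$ may change from line to line. Implied constants may also depend on $q$, but never on $D$ or $f$.

\section{Function field background}\label{sec:back}
\noindent\textbf{Forms.} Let $V_d=H^0(\PP^1,\cO(d))$ be the space of binary forms of degree $d$, which we identify with the polynomials of degree at most $d$. Divisibility and congruences between forms take the point $\infty$ into account. A \emph{prime} is a closed point of $\PP^1_{\F_q}$, and $|\fr|=q^{\deg\fr}$ for an effective divisor $\fr$.

If $r_1,r_2$ are non-zero forms of degree at most $(d+1)/2$, then their multiples in $V_d$ span the multiples of $\gcd(r_1,r_2)$. So if $\alpha\in V_d^\vee$ kills the multiples of one such form, there is a divisor $\fr$ with the property that $\alpha$ kills the multiples of such a form $r$ exactly when $\fr\mid r$. We call $\fr$ the \emph{denominator} of $\alpha$.

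For an effective divisor $\fm$ of degree less than $e$ and an invertible class $\zeta$ modulo $\fm$, we have
\begin{equation}\label{eq:pnt}
e\,\#\{x\in V_e(\F_q)\text{ irreducible}:x\equiv\zeta\bmod\fm\}=\frac{(q-1)q^e}{\#(\cO/\fm)^\times}+O(eq^{e/2}).
\end{equation}
To see this, detect the congruence with characters of $(\cO/\fm)^\times$. Those that are non-trivial on $\F_q^\times$ contribute nothing. The others are ray class characters of $\PP^1$, to which Weil's Riemann hypothesis applies \cite[Chapter 9]{Rosen}.

\smallskip
\noindent\textbf{Asymptotic cones.} Give the coordinates of $\A^N$ positive weights. The \emph{asymptotic cone} of a subvariety $Z$ is the common zero set of the top-weight parts of all polynomials vanishing on $Z$. It has the same dimension as $Z$. If a polynomial of weighted degree at most $b$ vanishes on $Z$, then its part of weight $b$ vanishes on the cone.

\smallskip
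\noindent\textbf{Cohomology.} Sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves with $\ell\ne p$, and $\psi$ is a non-trivial additive character of $\F_q$. We use the Grothendieck--Lefschetz trace formula, together with Deligne's theorem \cite{Deligne} that $H^a_c$ of a sheaf of weight $0$ has weights at most $a$.

We also use the following case of Katz's bound \cite[Theorem 12]{Katz}. Let $X\subset\A^N$ be defined by $r$ equations of degree at most $d$, and let $\phi$ be linear. Then the compactly supported Betti numbers of $X$ with coefficients in the Artin--Schreier sheaf $\mathcal L_\psi(\phi)$ have sum at most $C_d^{N+r}$, where $C_d$ depends only on $d$.

Let $w:\cX\to\A^m$ be a morphism, $i:w^{-1}(0)\to\cX$ the inclusion and $\cK$ a sheaf on $\cX$. Cup product with the pullback of the class of the origin gives a map $i^*\cK(-m)[-2m]\to i^!\cK$, and hence a \emph{Gysin map}
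\[
H_c^{a-2m}(w^{-1}(0),\cK)(-m)\longrightarrow H^a_c(\cX,\cK).
\]
It is the composite of the $m$ Gysin maps attached to the coordinates of $w$.

Now let $m=1$. We say that $w$ is \emph{trivial} at a point $P\in w^{-1}(0)$ if an \'etale neighbourhood of $P$ has a smooth morphism to some $T\times\A^1$, such that $w$ is the second coordinate and $\cK$ is pulled back from $T$. By relative purity, $i^*\cK(-1)[-2]\to i^!\cK$ is then an isomorphism near $P$. We shall verify triviality with the Jacobian criterion, as follows. Suppose that \'etale locally $\cX$ is the zero set in $T\times\A^N\times\A^1$ of a system $\Psi_2(\,\cdot\,,u,w)=0$, and that $\cK$ is pulled back from $T$. If $\partial\Psi_2/\partial u$ is surjective at $P$, then $w$ is trivial at $P$.

\begin{lemma}\label{le:gysin}
Let $\cX\subset\A^N_{\overline\F_q}$ be closed and stable under a $\Gm$-action with positive weights. Let $w$ and $z$ be homogeneous functions on $\cX$ of positive weight. Let $\cK$ be an equivariant sheaf whose support has dimension at most $d$. Suppose that $w$ is trivial at all points of $\{w=z=0\}$ outside a set of dimension at most $d'$, where $d'\ge0$. Then the Gysin map is an isomorphism for $a>d+d'+3$.
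\end{lemma}
\begin{proof}
For an equivariant complex on such a cone, $R\Gamma_c$ is the $!$-restriction to the origin. This is the contraction principle \cite{Springer,Braden}. Hence $R\Gamma_c(w^{-1}(0),i^!\cK)\to R\Gamma_c(\cX,\cK)$ is an isomorphism.

Let $\mathcal C$ be the cone of $i^*\cK(-1)[-2]\to i^!\cK$. The closure of its support is $\Gm$-stable, so each of its components contains the origin and meets $z=0$. It therefore has dimension at most $d'+1$. For the perverse $t$-structure, $\cK$ and $i^*\cK$ lie in ${}^pD^{\le d}$, and $i^!\cK$ lies in ${}^pD^{\le d+1}$ by \cite[4.1.10]{BBD}. So $\mathcal C\in{}^pD^{\le d+1}$. Thus the support of $\mathcal H^b(\mathcal C)$ has dimension at most $\min(d'+1,d+1-b)$. It follows that $H^a_c(\mathcal C)=0$ for $a>d+d'+2$.
\end{proof}

\section{Polynomial curves on the affine hypersurface}\label{sec:curves}
Let $\kk$ be algebraically closed, of characteristic $0$ or greater than $k_n$. For $v\in\kk^n$ with $v_1\cdots v_nF(v)\ne0$, put
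\[
Y_D(v)=\{y\in\kk[\tau]^n:\ \deg y_i\le e_i,\ y(0)=v,\ F(y)=F(v)\}.
\]
For $y\in Y_D(v)$, let $\cE_y$ be the kernel of the map $\bigoplus\cO(e_i)\to\cO(D)$ on $\PP^1$ given by the $F_i(y)$. Since $\sum y_iF_i(y)/k_i=F(v)$, this map is surjective over $\A^1$. At $\tau=\infty$ its cokernel has length
\[
\beta(y)=\min_i(k_i-1)j_i,\qquad j_i=e_i-\deg y_i .
\]
So $\cE_y$ has rank $n-1$ and degree $(\theta-1)D+\beta(y)$. For $0\le B\le e_n$, let $\df_B(y)$ be the corank of the induced map $\bigoplus V_{e_i-B}\to V_{D-B}$. Then
\begin{equation}\label{eq:def}
\df_B(y)=\beta(y)+h^1(\cE_y(-B))=h^0(\cE_y(-B))-(\theta-1)D+(n-1)(B-1).
\end{equation}

\begin{proposition}\label{pr:balanced}
There are $p_0,c_0>0$ and a non-zero weighted homogeneous $\Delta\in\mathbb Z[\bm x]$, divisible by $x_1\cdots x_nF$, with the following property. For each large $D\in L\mathbb N$ there is an integer $B\in[c_0D,e_n]$ such that
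\[
\dim\{y\in Y_D(v):\df_B(y)>B/3\}\le(\theta-1-c_0)D
\]
whenever $\operatorname{char}\kk>p_0$ and $\Delta(v)\ne0$.
\end{proposition}

\subsection{Characteristic zero}
Let $\kk=\mathbb C$, and let $U$ be the smooth irreducible hypersurface $F=1$. Call a point of $U$ \emph{generic} if it lies on no proper closed subset defined over $\overline{\mathbb Q}$. For $N\in L\mathbb N$, let $Y_N$ be the variety of all $y\in\mathbb C[\tau]^n$ with $\deg y_i\le N/k_i$ and $F(y)=1$. If $y$ has degrees $d_i\ge0$, put $h=\max k_id_i$. Let $\cE_y^\flat$ be the kernel of the surjection $\bigoplus\cO(d_i)\to\cO(h)$ given by the $F_i(y)$. It has degree $\sum d_i-h$.

Suppose that $y(0)$ is generic. Applying derivations of $\mathbb C$ to the coefficients of $y$ gives sections of $\cE^\flat_y$ whose values at $0$ span $T_{y(0)}U$. So all summands of $\cE_y^\flat$ have non-negative degree, and
\begin{equation}\label{eq:free}
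h^0(\cE_y^\flat)=\sum d_i-h+n-1,\qquad h^0(\cE_y^\flat(-1))=\sum d_i-h\le(\theta-1)h .
\end{equation}
These numbers bound the tangent spaces of the strata of $Y_N$ and $Y_N(y(0))$ on which the degrees are fixed. Since $h\le N-\beta(y)$, we find for generic $v$ that
\begin{equation}\label{eq:dim0}
\dim\{y\in Y_N(v):\beta(y)\ge b\}\le(\theta-1)(N-b)\qquad(0\le b\le N).
\end{equation}

\begin{lemma}\label{le:nondominant}
There is $c_1>0$ with the following property. Let $N$ be large and let $v\in U$ be generic. If all members of a closed set $Z\subset Y_N(v)$ map into one proper closed subset of $U$, then $\dim Z\le(\theta-1-c_1)N$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We may assume that $Z$ is irreducible. Replace it by the closure in $Y_N$ of its orbit under the substitutions $\tau\mapsto a\tau+b$. Let $Y$ be the closure of $\{y(0):y\in Z\}$. It is a proper irreducible closed subset of $U$, and it contains $v$ and the image of every $y\in Z$.

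We can arrange that $Y$ is a hypersurface in $U$. Indeed, $Z$ is defined over an algebraically closed field of finite transcendence degree. Lower this degree one step at a time, replacing $Z$ and $Y$ by their closures over the smaller algebraically closed field. The properties above persist while $Y\ne U$, and each step raises $\dim Y$ by at most one. Over $\overline{\mathbb Q}$ the closure of $Y$ is $U$, so at some stage $\dim Y=n-2$.

Call an irreducible closed set $Z'\subset Y_N$ \emph{admissible} if it is stable under $\tau\mapsto a\tau$, its members map into $Y$, and their values at $0$ are dense in $Y$. Let $d_i$ and $h$ refer to a very general member of $Z'$. Its value at $0$ is generic, so \eqref{eq:free} gives
\begin{equation}\label{eq:adm}
\dim Z'\le\sum d_i-h+n-1 .
\end{equation}

\emph{Step 2.} We claim that there is $\varepsilon_0>0$, depending only on the exponents, such that every admissible $Z'$ with $\dim Z'\ge(\theta-1-\varepsilon_0)N$ contains an admissible divisor on which all $n$ degrees are smaller.

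Suppose that $Z'$ has no such divisor. By \eqref{eq:adm},
\[
(\theta-1)(N-h)+\sum_i(h/k_i-d_i)\le\varepsilon_0N+n .
\]
Hence $h$ and all the $k_id_i$ are $N+O(\varepsilon_0N+1)$. Choose a polynomial $\Gamma$ vanishing to order one along $Y$, and put $M_{ij}=F_i\,\partial_j\Gamma-F_j\,\partial_i\Gamma$. Let $l_i$ be the coefficient of $\tau^{d_i}$ in $y_i$. There is a dense affine open set $Y^\circ\subset Y$ on which some $M_{ij}$ is invertible, and over which $\{l_1=\dots=l_n=0\}$ has codimension at least two in $Z'$. Let $R$ be the normalisation of the coordinate ring of $\{y\in Z':y(0)\in Y^\circ\}$. Let $K$ be its fraction field and $y\in R[\tau]^n$ the universal curve. By normality,
\begin{equation}\label{eq:hartogs}
R=\bigcap_iR[1/l_i].
\end{equation}
Scaling $\tau$ grades $R$ by the non-negative integers, and the coefficient of $\tau^b$ in $y_i$ has degree $b$.

On $\PP^1_K$, let $\mathcal T\subset\cE_y^\flat$ be the rank $n-2$ subbundle killed by $d\Gamma$, and write $\cE^\flat_y/\mathcal T\cong\cO(a)$. The derivations of $K/\mathbb C$ give $\dim Z'$ independent sections of $\mathcal T$, and these span its fibre at $0$. So $\dim Z'\le h^0(\mathcal T)=\deg\mathcal T+n-2$, whence $a\le\varepsilon_0N+n$.

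Let $P\in K[\tau]$ be the greatest common divisor of the $M_{ij}(y)$, normalised by $P(0)=1$. It divides a polynomial in $R[\tau]$ whose constant term is a unit. Since $R$ is normal, $P$ and all the $M_{ij}(y)/P$ lie in $R[\tau]$. Over $\A^1$ the bundle $\cE_y^\flat$ is generated by the Koszul relations among the $F_i(y)$. The relation between $F_i(y)$ and $F_j(y)$ is a section of $\cE_y^\flat(h-d_i-d_j)$, and $d\Gamma$ sends it to $M_{ij}(y)$. Thus $d\Gamma/P$ is the quotient map to $\cO(a)$, and
\[
\deg(M_{ij}(y)/P)\le a+h-d_i-d_j .
\]
Put $\varphi_j=P^{-1}\sum_iy_iM_{ij}(y)/k_i\in R[\tau]$. From $\sum y_iF_i(y)/k_i=1$ we get
\[
F_i(y)\varphi_j-F_j(y)\varphi_i=M_{ij}(y)/P .
\]
Expand the quotients $\varphi_i/F_i(y)$ in $K((1/\tau))$. Two of them differ by a series of degree at most $a+h-k_id_i-k_jd_j\le-N+O(\varepsilon_0N+1)$. For small $\varepsilon_0$ this is less than $-N_1$, where $N_1=(1-1/k_n)N$.

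So for $b\ge-N_1$ the coefficient of $\tau^b$ in $\varphi_i/F_i(y)$ does not depend on $i$. It lies in $R[1/l_i]$ for every $i$, and hence in $R$ by \eqref{eq:hartogs}. It is also homogeneous of degree $b$, so it vanishes if $b<0$. Let $\Lambda$ be the common polynomial part of these series. As $\deg F_i(y)\le N_1$, the polynomial $\varphi_i-\Lambda F_i(y)$ has negative degree and is zero. But then every $M_{ij}(y)$ vanishes. This contradiction proves the claim.

\emph{Step 3.} We may assume that $\dim Z\ge(\theta-1-\varepsilon_0/2)N$. Apply the claim $s=\lfloor\varepsilon_0N/2\rfloor$ times. This gives an admissible set of dimension $\dim Z-s$ with $d_i\le N/k_i-s$ for all $i$, and so with $h\le N-2s$. Since $\sum d_i-h\le d_n+\eta h/2$, the bound \eqref{eq:adm} yields
\[
\dim Z-s\le N/k_n-s+\eta(N-2s)/2+n .
\]
That is, $\dim Z\le(\theta-1)N-\eta s+n$, which proves the lemma.
\end{proof}

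\begin{lemma}\label{le:char0}
There are $c_2>0$ and $0<\varepsilon\le1/(2k_n)$ such that, for large $N$, generic $v\in U$ and $B_0=\lfloor\varepsilon N\rfloor$,
\[
\dim\{y\in Y_N(v):\df_{B_0}(y)>B_0/5\}\le(\theta-1-c_2)N .
\]
\end{lemma}
\begin{proof}
Take $\varepsilon=\min(c_1/(2n),1/(2k_n))$. The curves with $\beta(y)>B_0/5$ are covered by \eqref{eq:dim0}. By \eqref{eq:def}, it remains to treat an irreducible locally closed set $Z$ on which $h^1(\cE_y(-B_0))>0$.

Let $Z'$ be a component of a non-empty fibre of $y\mapsto y\bmod\tau^{B_0}$ on $Z$, so that $\dim Z'\ge\dim Z-nB_0$. Tangent vectors to $Z'$ lie in $\tau^{B_0}H^0(\cE_y(-B_0))$. Since $\cE_y(-B_0)$ has a negative summand, they do not span any fibre of $\cE_y$. By generic smoothness, the evaluation map $Z'\times\A^1\to U\times\A^1$ is not dominant.

Hence there is a polynomial $\sum_a\tau^a\Gamma_a(\bm x)$ that vanishes along every $y\in Z'$, and we can arrange that $\Gamma_0\ne0$ on $U$. Give the coefficient of $\tau^b$ in $y$ weight $b$. The asymptotic cone of $Z'$ lies in $Y_N(v)$, and its members satisfy $\Gamma_0(y)=0$. By Lemma \ref{le:nondominant}, $\dim Z\le(\theta-1-c_1)N+nB_0$.
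\end{proof}

\subsection{Passage to characteristic $p$}
\begin{proof}[Proof of Proposition \ref{pr:balanced}]
Fix a large $N$, and let $B_0=\lfloor\varepsilon N\rfloor$. Consider the points $v$ of $\{x_1\cdots x_nF\ne0\}\subset\A^n_{\mathbb Z}$ for which $\dim Y_N(v)\le(\theta-1)N$ and the bound of Lemma \ref{le:char0} holds. They form a constructible set that is stable under weighted scaling. By \eqref{eq:dim0} and Lemma \ref{le:char0}, it contains the generic point. So it contains $\{\Delta\ne0\}$ for some $\Delta$ of the required kind. Choose $p_0\geq k_n$ so that $\Delta\not\equiv0\bmod p$ for $p>p_0$.

Put $M=\lceil D/N\rceil$ and $B=MB_0$. Let $Z$ be an irreducible component of $\{y\in Y_D(v):\df_B(y)>B/3\}$, and let $y_0\in Z$. The polynomial $\Delta(y_0(\tau))$ is non-zero. So there are distinct $s_1,\dots,s_M\in\kk$ such that $v_a=y_0(s_a)$ satisfies $\Delta(v_a)\ne0$ for each $a$. Put $u=\prod(\tau-s_a)$ and $Z'=\{y\in Z:y\equiv y_0\bmod u\}$. Then $\dim Z'\ge\dim Z-nM$.

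Expand $y\in Z'$ in base $u$, writing $y_i=\sum_{b\le N/k_i}y_{i,b}u^b$ with $\deg y_{i,b}<M$. The digits $y_{i,0}$ are fixed. Give the coefficients of $y_{i,b}$ weight $b$, and put
\[
y^{(a)}_i(T)=\sum_by_{i,b}(s_a)T^b .
\]
When expansions are multiplied, carries only move to higher digits. So the $b$-th digit of $F(y)$ has weighted degree at most $b$, and its part of weight $b$, evaluated at $s_a$, is the coefficient of $T^b$ in $F(y^{(a)})$. Therefore the asymptotic cone of $Z'$ lies in $\prod_aY_N(v_a)$.

Now consider the linear map $\delta\mapsto\sum F_i(y)\delta_i$, where $\delta_i$ runs over the polynomials with digits in positions up to $N/k_i-B_0$. Its kernel contains $H^0(\cE_y(-B))$. A matrix entry from digit $b$ to digit $b'$ has weighted degree at most $b'-b$. The parts of exactly this weight form the direct sum of the maps $\delta\mapsto\sum F_i(y^{(a)})\delta_i$, with $\deg\delta_i\le N/k_i-B_0$. If a minor of the first matrix vanishes on $Z'$, then the corresponding minor of the second vanishes on the cone. So at every point of the cone
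\[
\sum_ah^0(\cE_{y^{(a)}}(-B_0))\ge\min_{y\in Z'}h^0(\cE_y(-B)).
\]
By \eqref{eq:def}, this gives $\sum_a\df_{B_0}(y^{(a)})\ge B/3-\theta N-nM\ge MB_0/4$, provided that $B_0\ge24n$ and $D$ is large. Each term is at most $N+1$, so at least $\varepsilon M/40$ terms exceed $B_0/5$. By the choice of $\Delta$,
\[
\dim Z\le nM+(\theta-1)MN-c_2\varepsilon MN/40 .
\]
This proves the proposition if $N$ was chosen large enough.
\end{proof}

\subsection{Regular curves}
From now on $\kk=\overline\F_q$, $p>p_0$, and $\Delta$ and $B$ are as in Proposition \ref{pr:balanced}. Call $y\in Y_D(v)$ \emph{balanced} if $\df_B(y)\le B/3$. Splitting $\cE_y$ into line bundles and using \eqref{eq:def}, we see that a balanced curve satisfies
\begin{equation}\label{eq:bal}
\beta(y)\le B/3,\qquad H^1(\cE_y(-\mu))=0\quad\text{for }\mu\le2B/3 .
\end{equation}
We change coordinates by $x_i(t)=t^{e_i}y_i(1/t)$, and write $\bm x$ and $\cE_{\bm x}$ in place of $y$ and $\cE_y$. Thus $x_i$ has leading coefficient $v_i$, we have $F(\bm x)=F(v)t^D$, and $j_i=\ord_0x_i$.

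For a non-zero polynomial $x_i$, let $m_i$ be the product of the powers $(t-a)^\mu$ exactly dividing $x_i$ for which $\mu\ge2$ or $a=0$. We say that $\bm x\in Y_D(v)$ is \emph{$\rho$-regular} if it is balanced, $\min_ij_i\le\rho$, and $\deg m_i\le B/(3n)$ for all $i$.

\begin{lemma}\label{le:regular}
Suppose that $\Delta(v)\ne0$. Then $\dim Y_D(v)\le(\theta-1)D+n$. Moreover, there is $c_3>0$ such that for $0\le\rho\le c_3D$ the curves that are not $\rho$-regular form a set of dimension at most
\[
(\theta-1)D-(1+\eta)\rho+n .
\]
\end{lemma}
\begin{proof}
Proposition \ref{pr:balanced} disposes of the curves that are not balanced.

Consider next the balanced curves with given orders $j_i\ge\rho$. Put $J=\min k_ij_i$ and $j_i'=\min(j_i,J)$. Then $2\rho\le J\le2\beta\le2B/3$. Let $\cE'\subset\cE_{\bm x}$ be the subsheaf on which the $i$-th coordinate vanishes to order at least $j_i'$ at $0$, for every $i$. The tangent spaces of our stratum lie in $H^0(\cE')$. Since $\cE'$ contains $\cE_{\bm x}(-J)$ with finite colength, $H^1(\cE')=0$ by \eqref{eq:bal}. Also $\min_i((k_i-1)j_i+j_i')=J$, so
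\[
h^0(\cE')=(\theta-1)D-\sum j_i'+J+n-1 .
\]
Now $j_n'\ge\rho$, and $j_i'\ge J/k_i$ for $i<n$. Hence $\sum j_i'-J\ge\rho+\eta J/2\ge(1+\eta)\rho$, as required. The case $\rho=0$ gives the bound for $\dim Y_D(v)$.

It remains to treat balanced curves with $\min j_l\le\rho$ and $\deg m_i>B/(3n)$ for some $i$. Put $\mu=\lfloor B/(6n)\rfloor$. For small $c_3$ we have $\beta\le k_n\rho\le\mu/4$. The polynomial $x_i$ has a monic divisor $r$ of degree $\mu$ with at most $\mu/2+1$ distinct zeros, such that either $r=t^\mu$ or $r(0)\ne0$. These $r$ form a family of dimension at most $\mu/2+1$.

At each zero of $r$, some $F_l(\bm x)$ with $l\ne i$ has order at most that of $F_i(\bm x)$. Away from $0$ this holds because $F(\bm x)$ does not vanish, and at $0$ it holds because $\beta<\mu\le j_i$. So the projection $\cE_{\bm x}\to\cO(e_i)$ is surjective at the zeros of $r$. By \eqref{eq:bal}, the condition $r\mid x_i$ cuts out a subspace of codimension $\mu$ in $H^0(\cE_{\bm x})$. Since $h^0(\cE_{\bm x})=(\theta-1)D+\beta+n-1$, the set in question has dimension at most $(\theta-1)D-\mu/4+n$. This is acceptable for small $c_3$.
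\end{proof}

\section{The auxiliary equation}\label{sec:aux}
Let $f\in V_D(\F_q)$ be non-zero. Put $\rho=\lfloor c_4D/p\rfloor$, where $c_4$ is small enough for Lemma \ref{le:regular} and for the inequalities below. Let $\varpi$ be a prime of degree
\[
1\le m\le\frac{\eta\rho}{2+2\eta}.
\]
Let $\Sigma$ be a square-free form of degree $\sigma\le2m\le\rho$ that is divisible by $\varpi$ and coprime to $f$. Fix $\bm\xi\in\prod V_{e_i}(\F_q)$ with
\[
F(\bm\xi)\equiv f\bmod\Sigma,\qquad\varpi\nmid\Delta(\bm\xi).
\]
Let $\mathcal A$ be the affine space of all $\bm x\in\prod V_{e_i}$ with $\bm x\equiv\bm\xi\bmod\Sigma$, and put
\[
\Phi(\bm x)=(F(\bm x)-f)/\Sigma\in V_{D-\sigma}.
\]
We treat both parts of Theorem \ref{th:asymp} together. In \emph{case I} we put $W(\bm x)=1$. In \emph{case II} we put $W(\bm x)=e_1\cdots e_n$ if all the $x_i$ are irreducible, and $W(\bm x)=0$ otherwise.

Let $\cG_\rho\subset V_{p\rho}$ be the span of $1,t^p,\dots,t^{p\rho}$. It is the set of $p$-th powers of elements of $V_\rho$, so it does not depend on the choice of coordinates on $\PP^1$. Let $\mathcal H=V_{D-\sigma-p\rho}$ and $b=\dim\mathcal H$. Define
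\[
X=\{(\bm x,G,h)\in\mathcal A\times\cG_\rho\times\mathcal H:\ \Phi(\bm x)=Gh\},\qquad X'=X\cap\{\varpi\mid G\}.
\]
Let $T$ and $T'$ be the sums of $W(\bm x)$ over $X(\F_q)$ and $X'(\F_q)$. The following estimate will replace the usual treatment of the minor arcs.

\begin{proposition}\label{pr:aux}
We have $T-q^mT'\ll C^Dq^{(\theta-1)D+b+m-\eta\rho/4}$.
\end{proposition}

\subsection{Sheaves and Betti numbers}
In case I let $\cF$ be the constant sheaf. In case II, consider the open set on which every $x_i$ is square-free, and let $\mathcal P_i$ be the permutation sheaf of the zeros of $x_i$ on it. For $1\le a_i\le e_i$, let $\cF$ be the extension by zero of $\bigotimes_i\bigwedge^{a_i}\mathcal P_i$. If a permutation $\gamma$ of $e$ objects has cycle lengths $d_j$, then $\det(1-U\gamma)=\prod(1-U^{d_j})$. Differentiating at $U=1$ gives
\[
\sum_{a=1}^e(-1)^{a-1}a\Tr\bigl(\gamma,\textstyle\bigwedge^a\bigr)=\begin{cases}e&\text{if $\gamma$ is an $e$-cycle,}\\0&\text{otherwise.}\end{cases}
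\]
So $W$ is a linear combination of the trace functions of the sheaves $\cF$, and the absolute values of the coefficients have sum at most $D^{2n}$. All these sheaves have weight $0$.

\begin{lemma}\label{le:betti}
The compactly supported Betti numbers of $X$ and $X'$ with coefficients in $\cF$ have sum at most $C^D$.
\end{lemma}
\begin{proof}
In case I this is Katz's bound. In case II, work over $\kk$ and move a zero of $\varpi$ to $\infty$. Then $x_i$ is a polynomial of degree exactly $e_i$. It is square-free if and only if $x_iA+x_i'A'=1$ has a solution with $\deg A<e_i-1$ and $\deg A'<e_i$, and this solution is unique.

On the square-free locus, $\bigwedge^{a}\mathcal P_i$ is a direct image from the finite \'etale cover that parametrises the factorisations $x_i=r\tilde r$ with $r$ monic of degree $a$. It is the direct image of the quadratic Kummer sheaf of $\operatorname{disc}r$. By the evaluation of quadratic Gauss sums, this Kummer sheaf is, up to a shift, the compactly supported cohomology of $\mathcal L_\psi(\Tr u^2)$, as $u$ ranges over $\kk[t]/(r)$. Finally, $\Tr u^2$ is the coefficient of $t^{a-1}$ in the remainder of $u^2r'$ on division by $r$.

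Take the coefficients of $A,A',r,\tilde r,u$, and those of the quotient and remainder in this division, as new variables. We obtain the cohomology of $\mathcal L_\psi$ of a linear function on a variety defined by $O(D)$ equations of bounded degree in $O(D)$ variables. Katz's bound applies again.
\end{proof}

\begin{lemma}\label{le:dimX}
We have $\dim X\le(\theta-1)D+b+\rho+n$.
\end{lemma}
\begin{proof}
Move a zero of $\varpi$ to $\infty$, and let $v$ be the vector of leading coefficients of $\bm\xi$. Give the coefficient of $t^a$ in $x_i$ weight $e_i-a$. The asymptotic cone of $\{\Phi=0\}$ lies in $Y_D(v)$. By Lemma \ref{le:regular}, the locus $G=0$ has dimension at most $(\theta-1)D+b+n$.

For fixed $G\ne0$, we claim that the condition $G\mid\Phi(\bm x)$ has codimension at least $p\rho$ in $\mathcal A$. Since $p\rho+\sigma\le e_n$, this is a local question. At a zero of $\Sigma$ the map $\Phi$ is smooth, because $f$ does not vanish there. At any other point, we need the solutions of $F(\bm x)\equiv f\bmod t^\mu$ to have codimension at least $\mu$ in $(\kk[t]/t^\mu)^n$.

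Fix the orders $j_i\le\mu$ of the $x_i$, and let $J=\min k_ij_i=k_lj_l$. If $J\ge\mu$, then the codimension is at least $\sum j_i\ge\theta\mu$. If $J<\mu$, then the other coordinates determine $x_l/t^{j_l}$ modulo $t^{\mu-J}$ up to finitely many choices. The codimension is then at least $\sum j_i+\mu-J\ge\mu$. This proves the claim.

So the locus $G\ne0$ has dimension at most $\dim\mathcal A-p\rho+\rho+1$. It remains to note that
\begin{equation}\label{eq:dimA}
\dim\mathcal A-p\rho=(\theta-1)D+b-(n-1)(\sigma-1)\le(\theta-1)D+b .\qedhere
\end{equation}
\end{proof}

\subsection{Degeneration}
Let $s_1,\dots,s_m$ be the zeros of $\varpi$ over $\kk$. Let $X_a\subset X_\kk$ be defined by $G(s_1)=\dots=G(s_a)=0$, so that $X_0=X_\kk$ and $X_m=X'_\kk$.

\begin{lemma}\label{le:step}
For $0\le a<m$, the Gysin map $H_c^{\iota-2}(X_{a+1},\cF)(-1)\to H^\iota_c(X_a,\cF)$ is an isomorphism for
\[
\iota>\iota_0:=2(\theta-1)D+2b-\eta\rho/2+2n+5 .
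\]
\end{lemma}
\begin{proof}
Choose the coordinate $t$ so that $s_{a+1}=\infty$. We now regard forms as polynomials, and scale $\Sigma$ to be monic of degree $\sigma-1$. Every $\bm x\in\mathcal A$ has the same vector $v$ of leading coefficients, and $\Delta(v)\ne0$. Put $\rho'=\rho-a$ and $\Pi=\prod_{l\le a}(t-s_l)^p$. After renaming $G$, the variety $X_a$ is given by $\Phi(\bm x)=\Pi Gh$ with $G\in\cG_{\rho'}$. The subvariety $X_{a+1}$ is the zero set of the coefficient $w$ of $t^{p\rho'}$ in $G$.

For a polynomial $r$ of nominal degree $d$, write $r^z(t)=z^dr(t/z)$. The nominal degrees of $\xi_i,f,\Sigma,\Pi$ are $e_i,D,\sigma-1,pa$. With a new variable $z$, put
\[
x_i=\xi_i^z+\Sigma^z\tilde x_i\quad(\tilde x_i\in V_{e_i-\sigma}),\qquad
\Psi=\frac{F(\bm x)-f^z}{\Sigma^z}-\Pi^zGh\in V_{D-\sigma}.
\]
Let $\cX$ be the scheme of all $(z,\tilde{\bm x},G,h)$ with $\Psi=0$. Give $t$ and $z$ weight $2$. Give weights to the coefficients of $\tilde x_i$, $G$ and $h$ so that these polynomials are homogeneous of weights
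\[
2(e_i-\sigma+1),\qquad2p\rho'+1,\qquad2(D-\sigma-p\rho)+1 .
\]
Then all coordinates have positive weight, and $\Psi$ is homogeneous.

Rescaling $t$ identifies $\cX\cap\{z\ne0\}$ with $\Gm\times X_a$, compatibly with $w$. Let $\cK$ be the pullback of $\cF$ to this open set, extended by zero. It is equivariant. We shall show that $w$ is trivial at the following points $P$ of $\{w=z=0\}$:
\begin{enumerate}
\item[(i)] those where $G=0$ and $\bm x$ is $\rho'$-regular;
\item[(ii)] those where $G\ne0$ and $\deg m_1\le e_1/2$.
\end{enumerate}
Note that $z=G=0$ implies $F(\bm x)=F(v)t^D$, so that $\bm x\in Y_D(v)$ in (i).

In both cases we use the following observation. A factorisation of a form into coprime factors, all but one of them monic, extends uniquely to an \'etale neighbourhood. In particular, $x_i=m_ib_i$ extends. Near $P$ the polynomial $b_i$ is square-free and coprime to $m_i$. So, \'etale locally, $\cK$ depends on $x_i$ only through $m_i$.

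\emph{Proof in case} (i). Choose $\nu$ with $j:=j_\nu\le\rho'$, and put $\kappa=k_\nu$. Extend also the factorisation $m_\nu=g\tilde m$, where $g=t^j$ at $P$. Put $r_\nu=1$, and $r_i=g^\kappa$ for $i\ne\nu$. By division with remainder, write
\[
b_i=b_i^0+\Sigma^zr_iu_i,\qquad u_i\in V_{e_i-\deg m_i-\deg r_i-\sigma},
\]
where $b_i^0$ is the leading term of $b_i$ plus a polynomial of degree less than $\deg(\Sigma^zr_i)$. The condition $\Sigma^z\mid x_i-\xi_i^z$ does not involve $u_i$. Since $g^p$ is a monic polynomial in $t^p$, we can also write
\begin{equation}\label{eq:frob}
G=G^0+w\,g^pt^{p(\rho'-j)},\qquad G^0\in\cG_{\rho'},\quad\deg G^0<p\rho'.
\end{equation}
Let $\Psi=\Psi_1+g^\kappa\Psi_2$ with $\deg\Psi_1<\kappa j$. Changing $\bm u$ alters $F(\bm x)$ by a multiple of $\Sigma^zg^\kappa$. Changing $w$ alters $G$ by a multiple of $g^p$, and $p>\kappa$. So $\Psi_1$ depends only on
\[
(z,g,\tilde m,(m_i)_{i\ne\nu},(b_i^0)_i,G^0,h).
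\]
Let $T_0$ be the scheme of these data, subject to the congruences modulo $\Sigma^z$ and to $\Psi_1=0$. Then $\cK$ is \'etale locally pulled back from $T_0$, and $\cX$ is cut out of $T_0\times\{\bm u\}\times\{w\}$ by $\Psi_2=0$.

At $P$, the derivative $\partial\Psi_2/\partial\bm u$ is the map on global sections induced by
\[
\bigoplus_i\cO(e_i-\deg m_i-\deg r_i-\sigma)\longrightarrow\cO(D-\sigma-\kappa j),\qquad\delta\longmapsto t^{-\kappa j}\sum_iF_i(\bm x)m_ir_i\delta_i .
\]
This map of sheaves is surjective. At $t=0$ the coefficient of $\delta_\nu$ is a unit, and at any other point some $x_i$ is non-zero. Multiplying the $i$-th coordinate by $t^{\kappa j}\prod_lm_l/(m_ir_i)$ embeds $\cE_{\bm x}(-\mu)$ in its kernel with finite colength, where
\[
\mu=\sigma+\kappa j+\sum\deg m_l\le(k_n+1)\rho+B/3\le2B/3 .
\]
By \eqref{eq:bal}, the kernel has no $H^1$. So $\partial\Psi_2/\partial\bm u$ is surjective, and $w$ is trivial at $P$.

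\emph{Proof in case} (ii). At $P$ we have $\deg G=p(\rho'-l)$ for some $l\ge1$. Working with polynomials in $t^p$, we can factor $G=G_1G_2$ near $P$. Here $G_1$ is monic of degree $p(\rho'-l)$, and $G_2\in\cG_l$ is a non-zero constant at $P$. The coefficient of $t^{pl}$ in $G_2$ is $w$.

Put $r=\Pi^zG_1$. As before, write $b_1=b_1^0+\Sigma^zru$ and $\Psi=\Psi_1+r\Psi_2$. Then $\Psi_1$ is independent of $u$, $h$ and $G_2$. At $P$, the derivative of $\Psi_2$ with respect to $(u,h)$ is
\[
(\delta u,\delta h)\longmapsto F_1(\bm x)m_1\,\delta u-G_2\,\delta h\in V_{D-\sigma-p(\rho-l)}.
\]
The second term gives all polynomials of degree at most $D-\sigma-p\rho$. The first gives a polynomial of each degree from $D-e_1+\deg m_1$ to $D-\sigma-p(\rho-l)$. Since $\deg m_1+\sigma+p\rho\le e_1$, the derivative is surjective. So $w$ is trivial at $P$.

\emph{Conclusion.} By Lemma \ref{le:regular}, the points with $z=G=0$ that are not covered by (i) form a set of dimension at most
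\[
d'=(\theta-1)D+b-(1+\eta)\rho'+n .
\]
If $\deg m_1>e_1/2$, then $x_1$ has at most $3e_1/4+1$ distinct zeros. This condition on $\tilde x_1$ has codimension at least $e_1/4-\sigma$. Also $h$ is determined by $\bm x$ and $G$ when $z=0$ and $G\ne0$. So the points with $G\ne0$ that are not covered by (ii) form a set of dimension at most $\dim\mathcal A-e_1/4+\sigma+\rho+1$. By \eqref{eq:dimA}, this is less than $d'$ for small $c_4$.

We apply Lemma \ref{le:gysin} with $d=(\theta-1)D+b+\rho+n+1$, which is allowed by Lemma \ref{le:dimX}. Our bound on $m$ gives $(1+\eta)\rho'\ge(1+\eta/2)\rho$, so $d+d'+3<\iota_0$. The Gysin map of $(\cX,\cK)$ is that of $(X_a,\cF)$ tensored with $H_c^*(\Gm)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:aux}]
The subvariety $X'$ is the zero set of the map $G\mapsto G\bmod\varpi$, which goes from $X$ to an $m$-dimensional vector space over $\F_q$. So the Gysin map
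\[
H_c^{\iota-2m}(X'_\kk,\cF)(-m)\longrightarrow H^\iota_c(X_\kk,\cF)
\]
commutes with Frobenius. Over $\kk$ it is the composite of the maps in Lemma \ref{le:step}, so it is an isomorphism for $\iota>\iota_0+2m$. These degrees cancel when we apply the trace formula to $T-q^mT'$. By Deligne's theorem and Lemma \ref{le:betti}, the other degrees contribute $O(C^Dq^{\iota_0/2+m})$.
\end{proof}

\section{Circle method}\label{sec:circle}
We keep the notation of Section \ref{sec:aux}. Our aim is to evaluate
\[
N(\Sigma,\bm\xi)=\sum_{\substack{\bm x\in\mathcal A(\F_q)\\F(\bm x)=f}}W(\bm x).
\]
Probabilities refer to independent uniform local variables, in $\cO_\pi^n$ in case I and in $(\cO_\pi^\times)^n$ in case II. In both cases we write $\fS_\pi$ and $\fS$ for the corresponding densities. Put $\mathcal V=q^{(\theta-1)D+n-1}$ in case I, and $\mathcal V=(q-1)^nq^{(\theta-1)D-1}$ in case II.

\subsection{The singular series}
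Let $A(\fr)$ be the multiplicative function on effective divisors given by
\[
A(\pi^\mu)=|\pi|^\mu\Prob\bigl(\pi^\mu\mid F(\bm x)-f\bigr)-|\pi|^{\mu-1}\Prob\bigl(\pi^{\mu-1}\mid F(\bm x)-f\bigr).
\]
Equivalently, $A(\fr)$ is the sum of the expected values of $\chi(F(\bm x)-f)$ over the primitive additive characters $\chi$ modulo $\fr$. We have $\fS_\pi=\sum_{\mu\ge0}A(\pi^\mu)$.

\begin{lemma}\label{le:ss}
If $\pi\nmid f$, then $\fS_\pi=1+A(\pi)$ and $|A(\pi)|\le C|\pi|^{-3/2}$. There is $c_5>0$ such that $\sum_\fr|\fr|^{c_5}|A(\fr)|\le C^D$. If $q\ge C$, then $\fS\gg(\log D)^{-C}$.
\end{lemma}
\begin{proof}
Expand each normalised sum of $\chi(x^{k_i})$ modulo $\pi$ in Gauss sums. This gives a bounded number of terms, each a multiplicative character of the frequency times a coefficient of size at most $C|\pi|^{-1/2}$. Summing over the frequency, we get
\[
|A(\pi)|\le C|\pi|^{(1-n)/2}\quad(\pi\nmid f),\qquad|A(\pi)|\le C|\pi|^{1-n/2}\quad(\pi\mid f).
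\]
Recall that $n\ge4$. For $\mu\ge2$, Hensel's lemma gives $A(\pi^\mu)=0$ if $\pi\nmid f$, and for all $\pi$ in case II. In case I, the normalised sum of $\chi(x^k)$ modulo $\pi^\mu$ is at most $k|\pi|^{-\mu/k}$, by the usual recursion from $\mu$ to $\mu-k$ (see \cite[Chapter 4]{Vaughan}). Hence $|A(\pi^\mu)|\le C|\pi|^{-(\theta-1)\mu}$.

At most $D$ primes divide $f$. So the Euler product gives the second assertion, with $c_5=\min(1/4,(\theta-1)/2)$.

For $\pi\mid f$, lifting only the non-zero solutions modulo $\pi$ gives $\fS_\pi\ge1-C/|\pi|$. The last assertion follows, since $\sum_{\pi\mid f}|\pi|^{-1}\le\log\log D+C$.
\end{proof}

\subsection{The major arcs}
\begin{proposition}\label{pr:count}
There is $c_6>0$ such that
\[
N(\Sigma,\bm\xi)=\mathcal V\,|\Sigma|\Prob(\bm x\equiv\bm\xi\bmod\Sigma)\prod_{\pi\nmid\Sigma}\fS_\pi+O\bigl(C^Dq^{(\theta-1)D-c_6\rho}\bigr).
\]
\end{proposition}
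\begin{proof}
For $\alpha\in V_{D-\sigma}^\vee(\F_q)$, put
\[
S(\alpha)=\sum_{\bm x\in\mathcal A(\F_q)}W(\bm x)\psi(\alpha(\Phi(\bm x))).
\]
Let $\nu(\alpha)$ be the number of $G\in\cG_\rho(\F_q)$ with $\alpha(G\mathcal H)=0$, and let $\nu'(\alpha)$ count those that are also divisible by $\varpi$. By orthogonality,
\[
N(\Sigma,\bm\xi)=q^{\sigma-D-1}\sum_\alpha S(\alpha),\qquad T=q^{b+\sigma-D-1}\sum_\alpha\nu(\alpha)S(\alpha).
\]
The second formula also holds for $T'$, with $\nu'$ in place of $\nu$. Dividing the estimate of Proposition \ref{pr:aux} by $(q^m-1)q^b$, we obtain
\begin{equation}\label{eq:major}
N(\Sigma,\bm\xi)=q^{\sigma-D-1}\sum_\alpha\lambda(\alpha)S(\alpha)+O\bigl(C^Dq^{(\theta-1)D-\eta\rho/4}\bigr),
\end{equation}
where
\[
\lambda(\alpha)=1-\frac{q^m\nu'(\alpha)-\nu(\alpha)}{q^m-1}.
\]
For $\fr=\prod\pi^{\mu_\pi}$, put $l(\fr)=\sum\lceil\mu_\pi/p\rceil\deg\pi\le\deg\fr$. Call $\alpha$ \emph{major} if it has a denominator $\fr$ with $l(\fr)\le\rho$. If $\alpha$ is not major, then only $G=0$ is counted by $\nu$ and $\nu'$, so $\lambda(\alpha)=0$. There are at most $q^{(p+1)\rho+1}$ major $\alpha$, and $\lambda(\alpha)\ll q^\rho$ for all of them. If $\alpha$ is major and $\varpi\nmid\fr$, then
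\[
\nu(\alpha)=q^{\rho+1-l(\fr)},\qquad\nu'(\alpha)=q^{\max(0,\rho+1-m-l(\fr))}.
\]
In this case $\lambda(\alpha)$ depends only on $\fr$ and lies in $[0,1]$, and it equals $1$ if $\deg\fr\le\rho-m$.

For major $\alpha$, the phase in $S(\alpha)$ depends only on $\bm x$ modulo $\Sigma\fr$, a divisor of degree at most $2p\rho<e_n$. In case I the $x_i$ are exactly equidistributed modulo $\Sigma\fr$, and in case II we apply \eqref{eq:pnt}. Thus
\[
S(\alpha)=q^{D+1}\mathcal V\;\mathbb E\bigl[\bm1_{\bm x\equiv\bm\xi\bmod\Sigma}\,\psi(\alpha(\Phi(\bm x)))\bigr]+O\bigl(D^nq^{\theta D-e_n/2+2np\rho}\bigr).
\]
For small $c_4$, these errors contribute $O(q^{(\theta-1)D-e_n/4})$ to \eqref{eq:major}.

Let $\pi\mid\Sigma$. Then $\pi\nmid f$, so by Hensel's lemma $\Phi(\bm x)$ is uniformly distributed modulo every power of $\pi$ when $\bm x\equiv\bm\xi\bmod\pi$. The expectation therefore vanishes unless $\fr$ is coprime to $\Sigma$. If $\fr$ is coprime to $\Sigma$, the expectations of the $\alpha$ with denominator $\fr$ have sum $\Prob(\bm x\equiv\bm\xi\bmod\Sigma)A(\fr)$.

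Finally, by Lemma \ref{le:ss}, the divisors with $\deg\fr>\rho-m\ge\rho/2$ contribute at most $C^Dq^{-c_5\rho/2}$ to $\sum|A(\fr)|$. So we may replace $\lambda$ by $1$ and extend the sum to all $\fr$ coprime to $\Sigma$. This gives the stated product.
\end{proof}

\section{Waring's problem}\label{sec:waring}
\begin{proof}[Proof of Theorem \ref{th:asymp}]
We have to evaluate the sum of $W(\bm x)$ over the solutions with $\Delta(\bm x)\ne0$. Put
\[
m=\Bigl\lfloor\rho\min\Bigl(\frac\eta{2+2\eta},\frac{c_6}{2n+1}\Bigr)\Bigr\rfloor .
\]
As $\Delta$ is weighted homogeneous, $\Delta(\bm x)$ is a form of degree $O(D)$. Choose distinct primes $\varpi_0,\dots,\varpi_r$ of degree $m$ that do not divide $f$, with $r\ll D$ so large that $rm$ exceeds this degree. There are enough such primes when $D$ is large.

For a non-zero constant $a$, the polynomials $F-a$ and $\Delta$ have no common factor. Indeed, every non-constant factor of $\Delta$ vanishes at the origin. So modulo each $\varpi_i$ there are $O(q^{m(n-1)})$ classes with $F(\bm\xi)\equiv f$, and $O(q^{m(n-2)})$ of them satisfy $\Delta(\bm\xi)\equiv0$.

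First count the solutions with $\varpi_0\nmid\Delta(\bm x)$. Apply Proposition \ref{pr:count} with $\Sigma=\varpi=\varpi_0$, and sum over $\bm\xi$. The factors $|\varpi_0|\Prob(\bm x\equiv\bm\xi)$ have sum $\fS_{\varpi_0}+O(q^{-m})$. Using Lemma \ref{le:ss} and the choice of $m$, we obtain
\[
\mathcal V\,\fS+O\bigl(C^Dq^{(\theta-1)D-m}\bigr).
\]

Now suppose that $\varpi_0\mid\Delta(\bm x)$ and $\Delta(\bm x)\ne0$. Then $\varpi_i\nmid\Delta(\bm x)$ for some $i\ge1$. For each $i$, apply Proposition \ref{pr:count} with $\Sigma=\varpi_0\varpi_i$ and $\varpi=\varpi_i$. There are $O(q^{m(2n-3)})$ relevant classes, and each contributes
\[
\ll C^Dq^{(\theta-1)D}\bigl(q^{-2m(n-1)}+q^{-c_6\rho}\bigr).
\]
So these solutions contribute $O(C^Dq^{(\theta-1)D-m})$ in total.

For large $D$ we have $m\ge2cD/p$, with $c>0$ depending only on the exponents. If $q\ge C_0^{\,p}$ and $C_0$ is large enough, then $C^D\le q^{cD/p}$. This proves the two asymptotic formulae. The lower bounds for the singular series are part of Lemma \ref{le:ss}.
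\end{proof}

\begin{proof}[Proof of Theorems \ref{th:mixed} and \ref{th:waring}]
For large $D$, the main term for $R^*(f)$ in Theorem \ref{th:asymp} exceeds the error term. Hence $R^*(f)>0$, which is Theorem \ref{th:mixed}. For $n=k+2$ exponents equal to $k$, the left side of \eqref{eq:hyp} is $1+1/k$, and $D/k=\lceil\deg f/k\rceil$. This gives Theorem \ref{th:waring}.
\end{proof}

\end{document}
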